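\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hd}{H^1_{0,\mathrm{div}}(\Omega)}
\newcommand{\dual}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}

\subjclass[2020]{35Q30, 76D03, 35A02, 35B27}

\begin{document}

\title[Multiple steady flows in every bounded domain]{Exponentially many steady Navier-Stokes flows in every bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stationary Navier-Stokes system with no-slip boundary conditions in an arbitrary bounded domain of dimension two or three. We prove that uniqueness fails in every such domain for a suitable smooth force. For simply connected domains this answers a question recorded by Maz'ya. More precisely, for every large $G$ there is an open set of forces with Grashof number at most $G$ for which the system has at least $2^{cG^{2/9}}$ solutions in dimension two and at least $2^{cG^{2/3}}$ solutions in dimension three. The proof uses no symmetry and no regularity of the domain. It rests on the fact that a dilute cloud of small eddies can produce any prescribed linear dependence of the Reynolds stress on the velocity.
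\end{abstract}

\maketitle

\section{Introduction}

The steady motion of a viscous incompressible fluid in a fixed container is one of the oldest subjects of mathematical hydrodynamics (see \cite{Galdi} and the references therein). Given a bounded domain $\Omega\subset\R^d$, $d=2,3$, a viscosity $\nu>0$ and a body force $f$, the velocity $u$ and the pressure $p$ solve
\begin{equation}\label{E:NS}
\begin{cases}
-\nu\Delta u+(u\cdot\nabla)u+\nabla p=f &\text{in }\Omega,\\
\dv u=0&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega.
\end{cases}
\end{equation}
Since the domain is fixed, we measure the size of the data by the Grashof number $\nu^{-2}\|f\|_{L^2(\Omega)}$, omitting the usual geometric factor. Solutions exist for all data by the work of Leray \cite{Leray}, and they are unique when the Grashof number is small. In smooth domains their number is finite for a generic force \cite{FT}.

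For large data uniqueness is expected to fail, but the rigorous examples depend on special geometries. Velte \cite{Velte} treated the flow between rotating cylinders. Yudovich treated the Kolmogorov flow with periodic conditions \cite{Yu65}, following Meshalkin and Sinai \cite{MS}, and a bounded three-dimensional vessel of revolution \cite{Yu67}. In a square with Navier boundary conditions, multiple solutions were obtained with computer assistance in \cite{AGK}. Other kinds of nonuniqueness are known in the whole plane \cite{GW} and for very weak solutions in high dimensions \cite{Luo}. In his list of open problems, Maz'ya \cite[Problem 67]{Mazya} asks for a proof that uniqueness fails for large data under Dirichlet conditions in simply connected domains. We refer to \cite{GNS} for a recent discussion of this question.

The main result of this paper is that uniqueness for \eqref{E:NS} fails in \emph{every} bounded domain, in both dimensions. Moreover, the number of solutions can grow exponentially in a power of the Grashof number.

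The difficulty is to find a compactly supported flow whose linearization has a real, simple and nondegenerate loss of invertibility. We do not look for it among explicit flows. A small eddy placed in a uniform stream exerts a stress which depends linearly on the stream. This is the anisotropic kinetic alpha effect of Frisch, She and Sulem \cite{FSS}. We fill a region with many such eddies, at a critical dilution as in the theory of perforated domains \cite{CM}, and show that the limiting stress can be \emph{any} continuous field of linear maps from velocities to traceless symmetric matrices. In this much larger class a fold can be built by hand, starting from the thermocapillary drop of Young, Goldstein and Block \cite{YGB}. The fold persists for a sufficiently fine cloud of eddies. Finally, we place $N$ small copies of the resulting flow in $\Omega$ and show that each copy can choose either of two states, which gives $2^N$ solutions. The insertion of a small whole-space structure into a bounded domain was used for the evolution problem in \cite{ABC}.

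The paper is organized as follows. Section \ref{S:setting} contains the notation and the main results. In Section \ref{S:folds} we introduce the linearized operators and the notion of fold. The homogenization of small eddies is carried out in Section \ref{S:hom}, and the attainable limits are identified in Section \ref{S:all}. A fold is constructed in Section \ref{S:construction}. After the weighted estimates of Section \ref{S:weights}, we conclude in Section \ref{S:proof}.

\section{Functional setting and main results}\label{S:setting}

Throughout the paper $d\in\{2,3\}$, $B_r$ is the open ball of radius $r$ centered at the origin, and $\dual{\cdot}{\cdot}$ is the integral of the scalar product of two vector fields. The traceless part of a matrix $F$ is $F^\circ$, and $a\odot b=\frac12(a\otimes b+b\otimes a)$.

We denote by $\Hd$ the closure in $H^1_0(\Omega)$ of the smooth, compactly supported, divergence-free fields. A \emph{solution} of \eqref{E:NS} is a field $u\in\Hd$ such that
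\[
\int_\Omega(\nu\nabla u-u\otimes u):\nabla\varphi=\int_\Omega f\cdot\varphi
\qquad\text{for all }\varphi\in\Hd.
\]

\begin{theorem}\label{T:main}
Let $\Omega\subset\R^d$ be a bounded domain and let $\omega\subset\Omega$ be open and nonempty. Set $\gamma=2/9$ if $d=2$ and $\gamma=2/3$ if $d=3$. There exist $c,G_0>0$ with the following property. For all $\nu>0$ and $G\geqslant G_0$ there are $f_0\in C_c^\infty(\omega;\R^d)$ and $\delta>0$ such that
\[
\|f_0\|_{L^2}+\delta\leqslant\nu^2G
\]
and, whenever $\|f-f_0\|_{L^2(\Omega)}<\delta$, problem \eqref{E:NS} has at least $2^{cG^\gamma}$ solutions. These solutions are at mutual distance at least $c\nu G^{2/9}$ in $L^\infty(\omega)$.
\end{theorem}

\begin{corollary}\label{C:main}
For every bounded domain $\Omega\subset\R^d$, simply connected or not, every $\nu>0$ and every $k\in\mathbb N$, there is a smooth force with compact support in $\Omega$ for which \eqref{E:NS} has at least $k$ solutions.
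\end{corollary}

\begin{remark}
We do not claim that the exponents $\gamma$ are optimal, and we do not study the dynamical stability of the solutions. The large datum in our results is the force. Flows with $f=0$ driven by the boundary are not considered.
\end{remark}

\section{Linearized operators and folds}\label{S:folds}

Let $\Gamma$ be the fundamental tensor of the Stokes system in $\R^d$. For a field $F$ of symmetric matrices we set
\[
\K F=-\Gamma*\dv F .
\]
The kernel of $\K$ is smooth away from the origin and homogeneous of degree $1-d$. If $F$ is bounded with compact support, then $w=\K F$ is H\"older continuous, and it is the only solution of
\begin{equation}\label{E:Stokes}
-\Delta w+\nabla p=-\dv F,\qquad\dv w=0
\end{equation}
vanishing at infinity. Notice that $\K F=\K F^\circ$. We shall also apply $\K$ to products of decaying fields, using the elementary bound
\begin{equation}\label{E:conv}
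\int_{\R^d}\frac{|x-y|^{1-d}}{(1+|y|)^{2d-2}}\,dy\leqslant C\,\frac{\log(2+|x|)}{(1+|x|)^{d-1}} .
\end{equation}
For $\mu\in L^1(\R^d;\R^d)$ let $E_\mu$ be the convolution of $\mu$ with the symmetric gradient of $\Gamma$. It is traceless, and $\dual{\mu}{\K F}=\int E_\mu:F$.

Let $\A$ be the finite-dimensional space of linear maps from $\R^d$ to the traceless symmetric matrices. A \emph{coefficient} is a bounded measurable function $\alpha\colon\R^d\to\A$ with compact support. It defines the compact operator
\[
T_\alpha w=\K(\alpha w)\qquad\text{on }L^\infty(\R^d;\R^d).
\]
To a vector field $U$ we associate $\alpha_Uw=2(U\odot w)^\circ$, and we write $T_U=T_{\alpha_U}$. If $\dv U=0$, the equation $w=T_Uw$ is the Navier-Stokes system linearized at $U$, with $\nu=1$. The dilation $\alpha\mapsto\rho^{-1}\alpha(\cdot/\rho)$ conjugates $T_\alpha$ by $w\mapsto w(\cdot/\rho)$.

We set
\[
\mathcal N(\alpha)=\ker(I-T_\alpha),\qquad
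\mathcal N^*(\alpha)=\{\mu\in L^1:\ \mu=\alpha^TE_\mu\}.
\]
By Fredholm theory these spaces have the same finite dimension, and the range of $I-T_\alpha$ is the annihilator of $\mathcal N^*(\alpha)$. Every $v\in\mathcal N(\alpha)$ is continuous and satisfies $|v(x)|\leqslant C(1+|x|)^{1-d}$. Every $\mu\in\mathcal N^*(\alpha)$ has compact support and, by iterating Young's inequality, is bounded. Hence $E_\mu$ is continuous. Both $v$ and $\mu$ are determined by the values of $v$ and $E_\mu$ on $\{\alpha\neq0\}$.

Suppose that $\alpha_t\to\alpha$ uniformly, with supports in a fixed ball. Then $\dim\mathcal N(\alpha_t)\leqslant\dim\mathcal N(\alpha)$ eventually. If equality holds, each element of $\mathcal N(\alpha)$ or $\mathcal N^*(\alpha)$ is a limit of elements of the corresponding spaces for $\alpha_t$.

\begin{lemma}\label{L:analytic}
Let $\alpha$ and $H$ be real analytic in an open set $D$. If $w=\K(\alpha w+H)$ is bounded, then $w$ is analytic in $D$. If $\mu\in\mathcal N^*(\alpha)$, then $E_\mu$ is analytic in $D$.
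\end{lemma}

\begin{proof}
Eliminating the pressure from \eqref{E:Stokes} gives $\Delta^2w=\Delta\dv F-\nabla\dv\dv F$, where $F=\alpha w+H$. Similarly, $\psi=\Gamma*\mu$ solves $\Delta^2\psi=-\Delta\mu+\nabla\dv\mu$, where $\mu=\alpha^TE_\mu$ is of first order in $\psi$. Both systems have principal part $\Delta^2$. Solutions of linear elliptic systems with analytic coefficients and data are analytic \cite{MN}.
\end{proof}

\begin{definition}
A coefficient $\alpha$ is a \emph{fold} if $\mathcal N(\alpha)$ is spanned by one field $v\neq0$ and $\K(v\otimes v)$ is not in the range of $I-T_\alpha$.
\end{definition}

The next three sections are devoted to the following result.

\begin{theorem}\label{T:fold}
There is a divergence-free field $U\in C_c^\infty(B_1;\R^d)$ such that $\alpha_U$ is a fold.
\end{theorem}

\section{Homogenization of small eddies}\label{S:hom}

If $I-T_\alpha$ is invertible, we define the \emph{response} $\chi(\alpha)\in\A$ by
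\[
\chi(\alpha)V=\int_{\R^d}\alpha\,(I-T_\alpha)^{-1}V\,dx,\qquad V\in\R^d,
\]
where $V$ is regarded as a constant field. Let $\A_0$ be the linear span of the responses $\chi(U)=\chi(\alpha_U)$ of all divergence-free $U\in C_c^\infty(\R^d)$ such that $I-T_U$ is invertible.

The dilation by $\rho$ multiplies $\chi$ by $\rho^{d-1}$. For $Q\in O(d)$, the field $QU(Q^T\cdot)$ has response
\[
(Q\chi)V=Q\,\chi(Q^TV)\,Q^T,\qquad\chi=\chi(U).
\]
Thus $\A_0$ is invariant under $O(d)$, and $Q=-I$ changes the sign of the response. We can therefore fix fields $U_1,\dots,U_m$ as above, supported in $B_1$, whose responses $\chi_1,\dots,\chi_m$ span $\A_0$ and come in opposite pairs.

Let $D$ be a ball or a spherical shell, and let $\alpha,\beta\in C(\overline D;\A_0)$ be extended by zero. Thanks to the opposite pairs, we can write
\[
\alpha_t:=\alpha+t\beta=\sum_{k=1}^mc_k(x,t)\chi_k\qquad\text{on }\overline D\times[-1,1],
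\]
with continuous $c_k\geqslant1$. Fix distinct points $p_1,\dots,p_m\in[0,1)^d$. For $h=1/n$, the points of $h(\mathbb Z^d+p_k)\cap D$ are called \emph{sites of type $k$}. Distinct sites are at distance at least $\theta h$, with $\theta>0$ fixed. For a site $z$ of type $k=k(z)$ we define $\rho_z$ by $\rho_z^{d-1}=c_k(z,t)h^d$, and we set
\[
u_{n,t}(x)=\sum_z\rho_z^{-1}U_{k(z)}\Big(\frac{x-z}{\rho_z}\Big).
\]
This field is smooth and divergence-free. Since $\rho_z=o(h)$, the \emph{cells} $z+\rho_zB_1$ are disjoint for large $n$.

\begin{lemma}\label{L:hom}
Let $t_n\to t$ and $u_n=u_{n,t_n}$. Let $g_n\to g$ uniformly, with $g$ bounded and uniformly continuous. Assume that $w_n$ is bounded in $L^\infty$ and $w_n=T_{u_n}w_n+g_n$. Then $|w_n-g_n|\leqslant C(1+|x|)^{1-d}$ and, along a subsequence, $w_n$ converges locally in measure to a solution of $w=T_{\alpha_t}w+g$. Moreover,
\begin{equation}\label{E:hom}
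\limsup_n\|w_n\|_\infty\leqslant C\|w\|_\infty,\qquad\int\alpha_{u_n}w_n\to\int\alpha_tw .
\end{equation}
\end{lemma}

\begin{proof}
Let $F_n=\alpha_{u_n}w_n$. The integral of $|F_n|$ over a cell is at most $C\rho_z^{d-1}\leqslant Ch^d$. This gives the decay of $w_n-g_n$. Along a subsequence, $F_n$ converges weakly as a measure to a bounded function $F$ supported in $\overline D$. We set $w=\K F+g$.

Given $x$, let $F_n^x$ be obtained from $F_n$ by deleting the cell, if any, whose site is at distance less than $\theta h/2$ from $x$. Summing over the remaining cells, we find
\[
\int_{|y-x|<r}|x-y|^{1-d}|F_n^x(y)|\,dy\leqslant Cr\qquad\text{for }r\geqslant h .
\]
Cutting the kernel smoothly at distance $r$ and using weak convergence, we deduce that $(\K F_n^x)(x)\to\K F(x)$ uniformly in $x$. Hence
\begin{equation}\label{E:local}
w_n(x)=w(x)+\K(F_n-F_n^x)(x)+o(1)\qquad\text{uniformly in }x .
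\end{equation}
On a cell of type $k$, the field $\widetilde w(y)=w_n(z+\rho_zy)$ therefore solves
\[
\widetilde w=T_{U_k}\widetilde w+w(z)+o(1)\qquad\text{in }B_1 .
\]
Since $I-T_{U_k}$ is invertible, $\widetilde w=(I-T_{U_k})^{-1}w(z)+o(1)$ in $B_1$. Consequently the integral of $F_n$ over the cell equals $c_k(z,t_n)h^d(\chi_kw(z)+o(1))$. Convergence of Riemann sums gives $F=\alpha_tw$ and the second claim in \eqref{E:hom}.

Finally, the middle term on the right-hand side of \eqref{E:local} is bounded by
\[
C(\|w\|_\infty+o(1))(1+|x-z|/\rho_z)^{1-d},
\]
where $z$ is the deleted site. This gives the first claim in \eqref{E:hom} and, since $\rho_z=o(h)$, the convergence in measure.
\end{proof}

\begin{corollary}\label{C:closure}
If $\alpha\in C(\overline D;\A_0)$ and $I-T_\alpha$ is invertible, then $\chi(\alpha)\in\A_0$.
\end{corollary}

\begin{proof}
Take $\beta=0$. If $\|w_n\|_\infty=1$ and $(I-T_{u_n})w_n\to0$ along a subsequence, the limit $w$ in Lemma \ref{L:hom} vanishes, which contradicts \eqref{E:hom}. So the operators $I-T_{u_n}$ are uniformly invertible for large $n$. Lemma \ref{L:hom} with $g_n=V$ now gives $\chi(u_n)\to\chi(\alpha)$, and $\chi(u_n)\in\A_0$ by definition.
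\end{proof}

\begin{corollary}\label{C:transfer}
Let $\alpha\in C(\overline D;\A_0)$ be a fold, with $\mathcal N(\alpha)=\R v$ and $\mathcal N^*(\alpha)=\R\mu$. Assume that $\dual{\mu}{T_\beta v}\neq0$ for some $\beta\in C(\overline D;\A_0)$. Then $\alpha_{u_{n,t}}$ is a fold for some $n$ and $t$.
\end{corollary}

\begin{proof}
Choose continuous, compactly supported fields $l,e$ with $\dual lv=\dual\mu e=1$, and consider on $L^\infty\times\R$ the Fredholm operators of index zero
\[
\mathcal B_\alpha(w,s)=\big(w-T_\alpha w+se,\ \dual lw\big).
\]
Since $\mathcal B_\alpha$ is injective, $\mathcal B_{\alpha_t}$ is invertible for $|t|\leqslant t_0$, with $t_0>0$ small. Let $(v_t,s(t))=\mathcal B_{\alpha_t}^{-1}(0,1)$. Testing with $\mu$ gives $s(t)=t\dual{\mu}{T_\beta v_t}$. After reducing $t_0$, the function $s$ vanishes only at $0$, where it changes sign.

As in the previous proof, Lemma \ref{L:hom} shows that the operators $\mathcal B_{n,t}$ associated with $u_{n,t}$ are uniformly invertible for $|t|\leqslant t_0$ and $n$ large. It also shows that their solutions converge to those of $\mathcal B_{\alpha_t}$ when $t$ and the data converge. The scalar component of $\mathcal B_{n,t}^{-1}(0,1)$ is continuous in $t$ and, for large $n$, has opposite signs at $\pm t_0$. Hence it vanishes at some $t_n$, and necessarily $t_n\to0$. The corresponding field $v_n$ spans the kernel of $I-T_{u_{n,t_n}}$, because $\mathcal B_{n,t_n}$ is injective.

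We have $v_n\to v$ locally in measure and $|v_n|\leqslant C(1+|x|)^{1-d}$. Thus $v_n\otimes v_n\to v\otimes v$ in $L^{3/2}\cap L^4$, and $\K(v_n\otimes v_n)\to\K(v\otimes v)$ uniformly. It follows that the scalar component of $\mathcal B_{n,t_n}^{-1}(\K(v_n\otimes v_n),0)$ tends to $\dual{\mu}{\K(v\otimes v)}\neq0$. This component would vanish if $\K(v_n\otimes v_n)$ were in the range of $I-T_{u_{n,t_n}}$.
\end{proof}

\section{The attainable coefficients}\label{S:all}

In this section we show that the restriction to $\A_0$ is void. For small $\varepsilon$ we have the convergent expansion
\[
\chi(\varepsilon\alpha)=\sum_{j\geqslant1}\varepsilon^j\chi^{(j)}(\alpha),\qquad\chi^{(j)}(\alpha)V=\int\alpha\,T_\alpha^{j-1}V .
\]
Therefore $\chi^{(j)}(\alpha_U)\in\A_0$ for every divergence-free $U\in C_c^\infty$. By Corollary \ref{C:closure}, also $\chi^{(j)}(\alpha)\in\A_0$ for every $\alpha\in C_c(\R^d;\A_0)$. Each $\chi^{(j)}$ is continuous for the norm $\sup(1+|x|)^{d+1}|\alpha(x)|$. So these facts extend to $\A_0$-valued Schwartz functions $\alpha$ and to fields $U=\nabla^\perp\psi$ with $\psi$ Schwartz. Here $x^\perp=(-x_2,x_1)$ if $d=2$ and $x^\perp=(-x_2,x_1,0)$ if $d=3$.

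\begin{lemma}\label{L:all}
$\A_0=\A$.
\end{lemma}

\begin{proof}
Fix a real Schwartz function $\varrho$ with compactly supported Fourier transform and $\int\varrho^3\neq0$. We multiply trigonometric polynomials by $\varrho(\delta x)$ and let $\delta\to0$. By Plancherel's theorem, $\delta^d\chi^{(j)}$ tends to $\int\varrho^j$ times the mean value of the corresponding periodic expression, in which $\K$ acts as a Fourier multiplier. In the cases below only nonzero frequencies contribute, and there the multiplier is smooth.

\emph{Step 1: a nonzero response.} Let $k_1=e_1$, $k_2=2e_2$ and $k_3=-k_1-k_2$, so that $k_1^\perp\cdot k_2=k_2^\perp\cdot k_3=k_3^\perp\cdot k_1=2$. We localize the stream function $\sum_j\sin(k_j\cdot x)$, whose velocity is $U=\sum_jk_j^\perp\cos(k_j\cdot x)$. With $k_j^*=k_j/|k_j|^2$,
\[
w_1:=T_UV=\sum_j(V\cdot k_j^*)\,k_j^\perp\sin(k_j\cdot x).
\]
The part of $U\cdot\nabla w_1+w_1\cdot\nabla U$ with frequency $\pm k_3$ is
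\[
(V\cdot\kappa_3)(k_2-k_1)^\perp\cos(k_3\cdot x),\qquad\kappa_3=k_1^*+k_2^* .
\]
We project it orthogonally to $k_3$ and divide by $-|k_3|^2$. The corresponding part of $T_Uw_1$ is
\[
-\lambda_3|k_3|^{-2}(V\cdot\kappa_3)\,k_3^\perp\cos(k_3\cdot x),\qquad\lambda_3=\frac{|k_1|^2-|k_2|^2}{|k_3|^2}.
\]
The frequencies $k_1$ and $k_2$ are treated by cyclic permutation. Taking the mean of $\alpha_UT_Uw_1$ and changing sign, we see that $\A_0$ contains
\[
\chi V=\sum_{j=1}^3\lambda_j(V\cdot\kappa_j)(\tau_j\otimes\tau_j)^\circ,\qquad\tau_j=k_j^\perp/|k_j| .
\]
In the plane of $e_1,e_2$ the values are
\[
(\lambda_1,\lambda_2,\lambda_3)=(-1,1,-\tfrac35),\quad
\kappa_1=(-\tfrac15,\tfrac1{10}),\quad\kappa_2=(\tfrac45,-\tfrac25),\quad\kappa_3=(1,\tfrac12).
\]
The contraction $c(\chi)=\sum_i(\chi e_i)e_i$ is then
\[
c(\chi)=\sum_j\lambda_j\Big((\tau_j\cdot\kappa_j)\tau_j-\frac{\kappa_j}{d}\Big)
=\Big(\frac{11}{25},\frac2{25}\Big)-\frac1d\Big(\frac25,-\frac45\Big)\neq0 .
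\]

\emph{Step 2: compressible velocities.} For $A\in\R^d$ consider
\[
\chi_A=\int_{O(d)}\big(A\cdot Qc(\chi)\big)\,Q\chi\,dQ\in\A_0,
\]
with normalized Haar measure. The map $(A,V)\mapsto\chi_AV$ is bilinear and $O(d)$-equivariant, with traceless symmetric values. Hence it is a multiple of $(A\odot V)^\circ$. The multiple is not zero, since $c(\chi_A)=|c(\chi)|^2A/d$. Thus $\alpha_A\in\A_0$ for every $A\in\R^d$, and we may now use coefficients $\alpha_{A(x)}$ with $\dv A\neq0$.

\emph{Step 3: conclusion.} Let $n,\tau$ be orthonormal vectors. We localize the field $A=\tau\cos(n\cdot x)+n\sin(n\cdot x)$. Since $\dv(2A\odot V)=V\cdot\nabla A+(\dv A)V$, we get
\[
T_AV=(V\cdot n)\tau\sin(n\cdot x)-\big(V-(V\cdot n)n\big)\cos(n\cdot x).
\]
The mean of $\alpha_AT_AV$ is $2(V\cdot n)\,n\odot\tau-(\tau\odot V)^\circ$. By Step 2, the map $V\mapsto(V\cdot n)\,n\odot\tau$ belongs to $\A_0$.

Let $\Lambda\in\A$ be orthogonal to $\A_0$. Step 2 gives $c(\Lambda)=0$. By what we have just proved, the quadratic field $(\Lambda x)x$ is everywhere parallel to $x$, so that $(\Lambda x)x=(b\cdot x)x$ for some vector $b$. Taking the Laplacian gives $b=c(\Lambda)=0$. Hence $(\Lambda x)y\cdot z$ is antisymmetric in $(x,y)$ and symmetric in $(y,z)$, which forces $\Lambda=0$.
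\end{proof}

\section{Construction of a fold}\label{S:construction}

Let $R$ be the reflection which changes the sign of $x_1$. A vector field is called \emph{even} or \emph{odd} if $w(Rx)=\pm Rw(x)$, and a matrix field if $F(Rx)=\pm RF(x)R$. The operator $\K$ preserves parity. We call a coefficient \emph{symmetric} if $\alpha(Rx)RV=R(\alpha(x)V)R$. In that case $T_\alpha$ preserves parity, the spaces $\mathcal N(\alpha)$ and $\mathcal N^*(\alpha)$ split into even and odd parts, and parts with the same parity have the same dimension.

Let $D=\{1-\epsilon<|x|<1+\epsilon\}$, where $\epsilon>0$ is fixed in the next lemma. We say that a pair $(\alpha,v)$ is \emph{admissible} if
\begin{enumerate}
\item $\alpha\in C(\overline D;\A)$, extended by zero, is symmetric and analytic in $D$;
\item $v\in\mathcal N(\alpha)$ is odd and has no zeros in $\overline D$;
\item $\K(v\otimes v)$ does not vanish identically in $D$.
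\end{enumerate}

\begin{lemma}\label{L:drop}
If $\epsilon$ is small enough, there is an admissible pair.
\end{lemma}

\begin{proof}
With $r=|x|$ and $\hat x=x/r$, a radial function $\phi$ defines the odd divergence-free field
\[
v_\phi=(d-1)\phi\,e_1+r\phi'\,(e_1-\hat x_1\hat x).
\]
Let $\phi_0=1+\frac d2(1-r^2)$ for $r\leqslant1$ and $\phi_0=r^{-d}$ for $r\geqslant1$. This function is $C^1$, and $\phi_0''$ jumps by $d(d+2)$ at $r=1$. The Lipschitz field $v_0=v_{\phi_0}$ solves the homogeneous Stokes system on both sides of the unit sphere $S$. The pressure is $p=0$ outside and $p=-d(d+2)(d-1)x_1$ inside. Collecting the jumps of $\partial_rv_0$ and $p$, we obtain
\[
-\Delta v_0+\nabla p=-d(d+2)(e_1-dx_1x)\delta_S=-\dv(F_0\delta_S),
\]
where $F_0=d(d+2)\hat x_1(I-\hat x\otimes\hat x)$. On $S$ we have $v_0=-e_1+dx_1x$, hence $|v_0|\geqslant1$.

We now average over dilations:
\[
v(x)=\frac1{2\epsilon}\int_{1-\epsilon}^{1+\epsilon}v_0(x/\rho)\,d\rho=\K F,\qquad F=\frac1{2\epsilon}F_0^\circ\,1_D .
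\]
The field $v$ is analytic in $D$ and, for small $\epsilon$, has no zeros in $\overline D$. The coefficient $\alpha V=|v|^{-2}(v\cdot V)F$ satisfies $\alpha v=F$, so (1) and (2) hold.

To check (3), note that $v=v_\phi$, where $\phi>0$ is the same average of $\phi_0$. We have
\[
\partial_iv_j-\partial_jv_i=\zeta\,(x_i\delta_{1j}-x_j\delta_{1i}),\qquad\zeta=\phi''+(d+1)\phi'/r,
\]
and in $D$
\[
\zeta(r)=-\frac{d(d+2)}{2\epsilon}\int_r^{1+\epsilon}\rho^{-2}\,d\rho .
\]
Up to a gradient, $v\cdot\nabla v$ equals $\zeta((v\cdot x)e_1-v_1x)$. The exterior derivative of the corresponding one-form is
\[
\big((d-1)(\zeta\phi)'-2\zeta\phi'\big)\,x_1\,dr\wedge dx_1 .
\]
If $\K(v\otimes v)=0$ in $D$, this form vanishes there. Then $\zeta$ solves a regular linear homogeneous equation of first order with $\zeta(1+\epsilon)=0$. Hence $\zeta\equiv0$ in $D$, which is false.
\end{proof}

\begin{lemma}\label{L:parallel}
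Let $(\alpha,v)$ be admissible. An even, analytic, divergence-free field in $D$ which is everywhere parallel to $v$ vanishes identically.
\end{lemma}

\begin{proof}
Write the field as $\lambda v$. The analytic function $\lambda$ satisfies $\lambda(Rx)=-\lambda(x)$ and $v\cdot\nabla\lambda=0$. On $D\cap\{x_1=0\}$ we have $\lambda=0$, while $v$, being odd, is a nonzero multiple of $e_1$. Hence $\lambda$ vanishes on an open set, and $D$ is connected.
\end{proof}

\begin{lemma}\label{L:simple}
There is an admissible pair with $\dim\mathcal N(\alpha)=1$.
\end{lemma}

\begin{proof}
Choose an admissible pair for which $\dim\mathcal N(\alpha)$ is minimal. Let $w\in\mathcal N(\alpha)$ be even or odd, and not zero. We have to show that $w$ is a multiple of $v$.

Let $E_1,\dots,E_q$ be the fields $E_\mu$ of a basis of the odd part of $\mathcal N^*(\alpha)$. Let $\beta$ be the restriction to $\overline D$ of a symmetric polynomial coefficient such that
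\begin{equation}\label{E:tangent}
\int_DE_i:\beta v=0,\qquad i=1,\dots,q .
\end{equation}
Then $y-T_\alpha y=T_\beta v$ has an odd solution, which is analytic in $D$ by Lemma \ref{L:analytic}. For small $t$ we set $v_t=v+ty$ and
\[
\alpha_tV=(\alpha+t\beta)V-t^2|v_t|^{-2}(v_t\cdot V)\,\beta y .
\]
We have $\alpha_tv_t=\alpha v+t(\alpha y+\beta v)$, hence $T_{\alpha_t}v_t=v_t$, and the pair $(\alpha_t,v_t)$ is admissible. By minimality, $\dim\mathcal N(\alpha_t)=\dim\mathcal N(\alpha)$. So $w$ is a limit of fields $w_t\in\mathcal N(\alpha_t)$. Testing their equation with $\mu\in\mathcal N^*(\alpha)$ gives $t\dual{\mu}{T_\beta w_t}=O(t^2)$. Therefore \eqref{E:tangent} implies $\int_DE_\mu:\beta w=0$.

Take $\mu\neq0$ with the same parity as $w$. By linear algebra, the last functional of $\beta$ is a linear combination of those in \eqref{E:tangent}. All these functionals are unchanged when $\beta$ is replaced by its symmetrization, so the relation holds for every polynomial $\beta$. By density,
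\begin{equation}\label{E:tensor}
E_\mu\otimes w=\sum_ia_iE_i\otimes v\qquad\text{in }D
\end{equation}
for some constants $a_i$. Since $E_\mu$ is analytic and not identically zero in $D$, we deduce that $w=\lambda v$ in $D$, with $\lambda$ continuous.

By Lemma \ref{L:parallel}, $w$ cannot be even. So $w$ is odd, and \eqref{E:tensor} applies to each $E_j$. It gives $\lambda E_j=\sum_ia_{ji}E_i$. Thus, on a dense subset of $D$, $\lambda(x)$ is an eigenvalue of the constant matrix $(a_{ji})$. Hence $\lambda$ is constant, and $w=\lambda v$ in $\R^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:fold}]
Let $(\alpha,v)$ be given by Lemma \ref{L:simple}. The space $\mathcal N^*(\alpha)$ is spanned by an odd field $\mu$, while $\K(v\otimes v)$ is even. So there is an even field $z$ with
\[
z-T_\alpha z=\K(v\otimes v).
\]
It is divergence-free, analytic in $D$, and not identically zero there by condition (3). By Lemma \ref{L:parallel}, its component $z'$ orthogonal to $v$ is not identically zero in $D$. Define $\beta V=(z'\cdot V)E_\mu$ on $\overline D$. Then $\beta v=0$ and, by analyticity,
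\[
\dual{\mu}{T_\beta z}=\int_D|z'|^2|E_\mu|^2>0 .
\]
For small $t$, the space $\mathcal N(\alpha+t\beta)$ is spanned by $v$, and $\mathcal N^*(\alpha+t\beta)$ is spanned by a field $\mu_t$ tending to $\mu$. Since
\[
\dual{\mu_t}{\K(v\otimes v)}=\dual{\mu_t}{z-T_\alpha z}=t\dual{\mu_t}{T_\beta z},
\]
the coefficient $\alpha+t\beta$ is a fold for small $t\neq0$.

Fix such a $t$ and let $\beta'V=(v\cdot V)E_{\mu_t}$ on $\overline D$. Then $\dual{\mu_t}{T_{\beta'}v}=\int_D|v|^2|E_{\mu_t}|^2>0$. By Lemma \ref{L:all}, Corollary \ref{C:transfer} applies, and it provides a smooth, compactly supported, divergence-free field whose coefficient is a fold. A dilation puts its support in $B_1$.
\end{proof}

\section{Weighted estimates}\label{S:weights}

We now return to the domain $\Omega$. After a translation, a dilation and a rescaling of the unknowns, we may assume that $\nu=1$ and $B_4\subset\omega$. For $F\in L^2(\Omega)$, let $\K_\Omega F\in\Hd$ be the weak solution of \eqref{E:Stokes} in $\Omega$. It is bounded in $H^1$, hence in $L^5(\Omega)$, by $C\|F\|_{L^2}$.

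\begin{lemma}\label{L:Dirichlet}
If $F$ is bounded and supported in $\overline{B_2}$, then
\begin{equation}\label{E:inner}
\|\K_\Omega F-\K F\|_{L^\infty(B_3)}+\|\K_\Omega F-\K F\|_{L^5(\Omega)}\leqslant C\|F\|_{L^1}.
\end{equation}
For every $F$ such that the right-hand side below is finite,
\begin{multline}\label{E:outer}
\|\K_\Omega F\|_{L^\infty(B_2)}+\|\K_\Omega F\|_{L^8(B_3)}+\|\K_\Omega F\|_{L^5(\Omega)}\\
\leqslant C\big(\|F\|_{L^4(B_3)}+\|F\|_{L^{5/2}(\Omega)}\big).
\end{multline}
\end{lemma}

\begin{proof}
In the first case, $\K F$, its pressure and their derivatives are bounded by $C\|F\|_{L^1}$ outside $B_{5/2}$. We cut off $\K F$ in the shell $B_4\setminus B_3$ and restore the divergence constraint there by the Bogovskii operator. The resulting field belongs to $\Hd$ and solves \eqref{E:Stokes} up to a force bounded by $C\|F\|_{L^1}$. The energy estimate gives the $L^5$ bound. Since $\K_\Omega F-\K F$ is biharmonic in $B_4$, the $L^\infty$ bound follows.

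As for \eqref{E:outer}, the field $\K_\Omega F-\K(F1_{B_\rho})$ is biharmonic in $B_\rho$ for $\rho=3,4$, with $L^1(B_\rho)$ norm at most $C\|F\|_{L^2}$. By Young's inequality, $\K$ maps $L^4$ to $L^\infty$ and $L^{5/2}$ to $L^8$ on bounded sets.
\end{proof}

Let $\eta\in(0,1)$, and let $\ell>0$ be small in terms of $\eta$. From now on, the constants $C$ are independent of $\eta$ and $\ell$. We define $h$, $\sigma$ and $a$ by
\[
h^{-d}=\eta^2\ell^{3/2-d},\qquad\sigma=h^{-d}\ell^{d-2}=\eta^2\ell^{-1/2},\qquad a=\eta\ell^{1/2}.
\]
Thus $\ell\ll h\ll1$, $\log(1/\ell)\leqslant\sigma$, and
\begin{equation}\label{E:parameters}
\ell\sigma=\eta a,\qquad a\sigma=\eta^3,\qquad\ell\sigma^2=\eta^4 .
\end{equation}
Let $x_1,\dots,x_N$ denote the points of $h\mathbb Z^d\cap B_{1/2}$, so that $N$ is comparable to $h^{-d}$. For a vector field $w$ and a matrix field $F$ we write
\begin{gather*}
w^{[j]}(x)=\ell^{-1}w\Big(\frac{x-x_j}\ell\Big),\qquad F^{[j]}(x)=\ell^{-2}F\Big(\frac{x-x_j}\ell\Big),\\
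w_{[j]}(y)=\ell\,w(x_j+\ell y),\quad y\in\overline{B_1}.
\end{gather*}
Observe that $\K F^{[j]}=(\K F)^{[j]}$. We introduce the weights
\[
m_j(x)=\ell^{-1}(1+|x-x_j|/\ell)^{1-d},\qquad m=\sum_jm_j,
\]
and the norm
\[
\|w\|_X=\sup_{B_2}\frac{|w|}m+\sigma^{-1}\big(\|w\|_{L^8(B_3\setminus B_2)}+\|w\|_{L^5(\Omega\setminus B_2)}\big).
\]
Comparing sums with integrals, we see that $m\geqslant\sigma/C$ in $B_2$, that $m\leqslant C\sigma$ outside $B_2$, and that $m(x)-m_j(x)\leqslant C\sigma$ if $x_j$ is a point nearest to $x$.

Let $U$ be given by Theorem \ref{T:fold}, and let $v$ span $\mathcal N(\alpha_U)$.

\begin{lemma}\label{L:weights}
The following estimates hold.
\begin{enumerate}
\item If $|F_i|\leqslant1_{B_1}$ for all $i$, then $Z=\K_\Omega\sum_iF_i^{[i]}$ satisfies $\|Z\|_X\leqslant C$ and, for each $j$,
\[
|Z-(\K F_j)^{[j]}|\leqslant C(m-m_j+\sigma)\qquad\text{in }B_2 .
\]
\item $\|\K_\Omega(W\otimes W)\|_X\leqslant C\sigma\|W\|_X^2$.
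\item Let $\|W\|_X\leqslant C_0$, $|b|\leqslant2$ and $0\leqslant\varepsilon\leqslant1$. If
\[
|W-bv^{[j]}|\leqslant C_0(m-m_j+\sigma+\varepsilon m)\qquad\text{in }B_2,
\]
then, with $C$ depending on $C_0$,
\[
\big\|(\K_\Omega(W\otimes W))_{[j]}-b^2\K(v\otimes v)\big\|_{L^\infty(B_1)}\leqslant C(\eta^2+\varepsilon).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\K F_i^{[i]}|\leqslant Cm_i$ and $\sum_i\|F_i^{[i]}\|_{L^1}\leqslant C\sigma$. So (1) follows from \eqref{E:inner}.

Next, set $J[g](x)=\int_{B_2}|x-y|^{1-d}g(y)^2\,dy$. By \eqref{E:conv}, $J[m_i]\leqslant C\log(1/\ell)\,m_i\leqslant C\sigma m_i$ in $\Omega$. Moreover, $\int_{B_2}m_i^2\leqslant C\ell^{d-2}\log(1/\ell)$. Since $m^2\leqslant C(\sigma^2+\sum_im_i^2)$, we obtain
\begin{equation}\label{E:J}
J[m]\leqslant C(\sigma^2+\sigma m)\quad\text{in }\Omega,\qquad\int_{B_2}m^2\leqslant C\sigma^2 .
\end{equation}
We split $W\otimes W$ into its parts inside and outside $B_2$. We estimate the first by \eqref{E:inner} and \eqref{E:J}, and the second by \eqref{E:outer}. This gives (2). It also gives
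\begin{equation}\label{E:split}
\big|\K_\Omega(W\otimes W)-\K(1_{B_2}W\otimes W)\big|\leqslant C\sigma^2\|W\|_X^2\qquad\text{in }B_2 .
\end{equation}

To prove (3), let $|x-x_j|\leqslant\ell$. By \eqref{E:conv}, $\ell J[m_j](x)\leqslant C$. The argument for \eqref{E:J}, with the index $j$ omitted, gives $J[m-m_j+\sigma](x)\leqslant C\sigma^2$. Hence, by \eqref{E:parameters},
\[
\ell J\big[|W-bv^{[j]}|\big](x)\leqslant C(\eta^4+\varepsilon^2).
\]
Since $|v^{[j]}|\leqslant Cm_j$, the Cauchy-Schwarz inequality yields
\[
\ell\,\big|\K\big(1_{B_2}(W\otimes W-b^2v^{[j]}\otimes v^{[j]})\big)(x)\big|\leqslant C(\eta^2+\varepsilon).
\]
The part of $v^{[j]}\otimes v^{[j]}$ outside $B_2$ contributes at most $C\ell^{2d-3}\leqslant C\eta^4$, and the error in \eqref{E:split} contributes at most $C\ell\sigma^2=C\eta^4$.
\end{proof}

\section{Proof of the main results}\label{S:proof}

Since $\alpha_U$ is a fold, we can normalize $\mu\in\mathcal N^*(\alpha_U)$ by $\dual{\mu}{\K(v\otimes v)}=1$. As $E_\mu$ is not identically zero in $B_1$, there is a symmetric matrix field $H\in C_c^\infty(B_1)$ with $\dual{\mu}{\K H}=-1$. We also choose $l\in C_c(B_1)$ with $\dual lv=1$. Regarding $T_U$ as an operator on $C(\overline{B_1})$, we fix a bounded linear operator $\mathcal R$ on this space such that
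\[
\dual{l}{\mathcal Rg}=0\ \text{ for all }g,\qquad(I-T_U)\mathcal Rg=g\ \text{ if }\dual\mu g=0 .
\]
We set
\begin{gather*}
u_0=\sum_jU^{[j]},\qquad H_\ell=\sum_jH^{[j]},\\
f_0=-\Delta u_0+(u_0\cdot\nabla)u_0-a^2\dv H_\ell .
\end{gather*}
The force $f_0$ is smooth and supported in $B_1$, and
\begin{equation}\label{E:force}
\|f_0\|_{L^2}\leqslant C\ell^{-3}(N\ell^d)^{1/2}\leqslant C\ell^{-9/4}.
\end{equation}

Let $\|f-f_0\|_{L^2(\Omega)}<\delta$, and let $y_0\in\Hd$ solve the Stokes system with force $a^{-2}(f-f_0)$. By interior regularity, $y_0$ is continuous in $\Omega$. We choose $\delta\in(0,1]$ so small that $\|y_0\|_{L^\infty(B_3)}+\|y_0\|_{L^5(\Omega)}\leqslant1$. A direct substitution shows that $u=u_0+aW$ solves \eqref{E:NS} if
\begin{equation}\label{E:W}
W=\K_\Omega(\alpha_{u_0}W)+a\big(\K_\Omega(W\otimes W+H_\ell)+y_0\big).
\end{equation}

\begin{lemma}\label{L:signs}
If $\eta$ is small, and $\ell$ is small in terms of $\eta$, then for every $s\in\{-1,1\}^N$ equation \eqref{E:W} has a solution $W\in\Hd$ such that
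\[
|\dual{l}{W_{[j]}}-s_j|\leqslant\tfrac12,\qquad j=1,\dots,N .
\]
\end{lemma}

\begin{proof}
Let $M\geqslant1$ be a constant to be chosen, and assume that $M\eta^3\leqslant1$. We consider the closed, bounded, convex set $\mathcal C$ of all triples
\[
(b,\xi,y)\in\R^N\times C(\overline{B_1})^N\times L^5(\Omega)
\]
such that $|b_j-s_j|\leqslant\frac12$, $\|\xi_j\|_\infty\leqslant M$ and $\|y\|_X\leqslant M\sigma$. To each triple we associate
\begin{align*}
Z&=\K_\Omega\sum_j\big(\alpha_U(b_jv+a\xi_j)\big)^{[j]},\qquad W=Z+ay,\\
\widetilde y&=\K_\Omega(W\otimes W+H_\ell)+y_0,\\
g_j&=a^{-1}\big(Z_{[j]}-T_U(b_jv+a\xi_j)\big)+\widetilde y_{[j]},\\
r_j&=g_j-b_j^2\K(v\otimes v)-\K H,
\end{align*}
and finally
\[
\widetilde b_j=s_j\big(1-\dual{\mu}{r_j}\big)^{1/2},\qquad\widetilde\xi_j=\mathcal Rg_j .
\]

We first show that $(\widetilde b,\widetilde\xi,\widetilde y)$ is well defined and belongs to $\mathcal C$. The constants below do not depend on $M$. Since $aM\leqslant a\sigma M=M\eta^3\leqslant1$, part (1) of Lemma \ref{L:weights} gives $\|W\|_X\leqslant C$ and
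\[
|W-b_jv^{[j]}|\leqslant C(m-m_j+\sigma+M\eta^3m)\qquad\text{in }B_2 .
\]
Parts (1) and (2) then give $\|\widetilde y\|_X\leqslant C_1\sigma$.

We now estimate $r_j$ on $B_1$. By part (1) and \eqref{E:parameters}, the first term of $g_j$ is bounded by $C\ell\sigma/a=C\eta$. In the same way, $|(\K_\Omega H_\ell)_{[j]}-\K H|\leqslant C\ell\sigma$, while $|(y_0)_{[j]}|\leqslant\ell$. The quadratic term is controlled by part (3), with $\varepsilon=M\eta^3$. Altogether,
\[
\|r_j\|_\infty\leqslant C(\eta+M\eta^3).
\]
In particular, $\|\widetilde\xi_j\|_\infty\leqslant C_2$. We choose $M=\max\{1,C_1,C_2\}$, and then $\eta$ so small that $M\eta^3\leqslant1$ and $|\dual{\mu}{r_j}|\leqslant\frac12$. Then $|\widetilde b_j-s_j|\leqslant\frac12$, so that $\mathcal C$ is mapped into itself.

For fixed $\ell$, the field $W$ is uniformly bounded in $L^\infty(B_2)$ and depends continuously on the triple in $L^5(\Omega)$. Hence $W\otimes W$ depends continuously on it in $L^4(B_2)\cap L^2(\Omega)$. By the decomposition used in Lemma \ref{L:Dirichlet}, the map is continuous and the fields $g_j$ are equicontinuous. Moreover, $\widetilde y$ is bounded in $\Hd$, which is compactly embedded in $L^5(\Omega)$. Schauder's theorem provides a fixed point.

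At the fixed point,
\[
\dual{\mu}{g_j}=b_j^2-1+\dual{\mu}{r_j}=0,
\]
so $(I-T_U)\xi_j=g_j$. Since $y=\widetilde y$, we obtain
\[
W_{[j]}=T_U(b_jv+a\xi_j)+ag_j=b_jv+a\xi_j .
\]
Therefore $Z=\K_\Omega(\alpha_{u_0}W)$, which gives \eqref{E:W}, and $\dual{l}{W_{[j]}}=b_j$.
\end{proof}

We now fix $\eta$ as in Lemma \ref{L:signs}. Given a large $G$, we take $\ell=C'G^{-4/9}$, with $C'$ so large that \eqref{E:force} yields $\|f_0\|_{L^2}+\delta\leqslant G$. Then
\[
N\geqslant c\,\ell^{3/2-d}\geqslant c'G^{(4d-6)/9}=c'G^\gamma .
\]
For each $s\in\{-1,1\}^N$, Lemma \ref{L:signs} gives a solution $u^s=u_0+aW$ of \eqref{E:NS}. If $s_j\neq s_j'$, then $|\dual{l}{(u^s-u^{s'})_{[j]}}|\geqslant a$, and so
\[
\|u^s-u^{s'}\|_{L^\infty(\omega)}\geqslant\frac{a}{\ell\,\|l\|_{L^1}}\geqslant c\,\ell^{-1/2}\geqslant c'G^{2/9}.
\]
Thus the $2^N$ solutions are distinct and separated as claimed. Undoing the normalization made in Section \ref{S:weights} completes the proof of Theorem \ref{T:main}. Corollary \ref{C:main} follows by taking $f=f_0$ and $G$ large. \qed

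\end{document}
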